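\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\oh}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Em}{\mathfrak M}
\newcommand{\Cris}{\mathsf{Cris}}
\newcommand{\Ddr}{D_{\mathrm{dR}}}
\newcommand{\Dcr}{D_{\mathrm{cris}}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
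\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dv}{div}

\title[Crystalline lattices and zero-cycles]{Duality for crystalline lattices and zero-cycles on products of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a $p$-adic field. We compute all Yoneda $\Ext$ groups in the exact category of lattices in crystalline representations of $G_K$, and show that they satisfy a duality of dimension three. We then apply this duality to zero-cycles. For a product of two pointed curves with good reduction, we prove that the Albanese kernel modulo its maximal divisible subgroup is Pontryagin dual to a group of extensions of the Tate modules of the two Jacobians: the exponential extensions of Bloch and Kato, modulo those which come from exact sequences of $p$-divisible groups. Thus zero-cycles measure the failure of exactness of the Breuil--Kisin functor. There is no hypothesis on $p$, on the ramification of $K$, or on the Newton polygons. As an application, when neither curve is ordinary, the number of generators of the kernel of the $p$-adic cycle class map grows linearly with the degree of the base field.
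\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\QQ_p$, with ring of integers $\oh_K$, residue field $k$, ramification index $e_K$ and absolute Galois group $G_K$. Write $\Cris$ for the exact category of $G_K$-stable lattices in crystalline representations. The local Selmer group $H^1_f(K,T)$ of Bloch and Kato \cite{BK} is the Yoneda group $\Ext^1_{\Cris}(\ZZ_p,T)$.

Integral $p$-adic Hodge theory describes the objects of $\Cris$, but it does not describe its exact sequences: the functors to Breuil--Kisin modules and, in weights $0$ and $1$, to $p$-divisible groups are not exact. \v Coupek, Gazaki and Marmora \cite{CGM} proved that they do preserve extensions of $\ZZ_p$ by a lattice with non-negative Hodge--Tate weights. They used this to lift to an $\Ext^2$ group the cup product
\[
A_1(K)\otimes A_2(K)\longrightarrow H^2(K,T_pA_1\otimes T_pA_2)
\]
attached to two abelian varieties with good reduction. Their motivation was the Albanese kernel of a product of curves. They suspected that $\Ext^2$ sees more of it than Galois cohomology does, so that the $p$-adic cycle class map should have a kernel for supersingular elliptic curves over very ramified fields.

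We show that $\Ext^2$ accounts for all of the Albanese kernel modulo divisible cycles, and that this quotient is dual to the failure of exactness itself. The first step is to compute the $\Ext$ groups.

\begin{introtheorem}[Theorem~\ref{thm:duality}]\label{thmA}
There is an isomorphism $\Ext^3_{\Cris}(\ZZ_p,\ZZ_p(1))\simeq\QQ_p/\ZZ_p$. For every crystalline lattice $T$ and every $i$, the Yoneda product
\[
\Ext^{3-i}_{\Cris}(T,\ZZ_p(1))\times \Ext^i_{\Cris}(\ZZ_p,T)\longrightarrow\QQ_p/\ZZ_p
\]
is a perfect pairing. In particular, $\Ext^2_{\Cris}(\ZZ_p,T)$ is the Pontryagin dual of $H^1_f(K,T^*(1))$.
\end{introtheorem}

Now let $A_1,A_2$ be abelian varieties over $K$ with good reduction, and let $A_2^t$ be the dual of $A_2$. Put $T=T_pA_1\otimes T_pA_2$. The group $H^1_f(K,T^*(1))$ classifies crystalline extensions
\begin{equation}\tag{$\epsilon$}
0\longrightarrow T_pA_2^t\longrightarrow T_\epsilon\longrightarrow T_pA_1\longrightarrow0 .
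\end{equation}
Each of these comes from a complex of $p$-divisible groups over $\oh_K$, which need not be exact. Let $\F$ be the subgroup of classes for which it is exact, or equivalently for which the sequence of Breuil--Kisin modules is exact. We call
\[
\Delta=H^1_f(K,T^*(1))/\F
\]
the \emph{exactness defect}. Let $\Delta_e\subseteq\Delta$ be the image of $H^1_e(K,T^*(1))$, that is, of the extensions which split up to isogeny on the special fibre.

On the side of cycles, let $\K=K(K;A_1,A_2)$ be the group of Somekawa \cite{Som}. It is generated by symbols $\{a_1,a_2\}_{L/K}$, with $L/K$ finite and $a_i\in A_i(L)$. If $A_i$ is the Jacobian of a curve $C_i$ with a rational point, then $\K$ is the Albanese kernel of $C_1\times C_2$ \cite{RS}. The Yoneda product of $\epsilon$ with the Kummer extensions of $a_1$ and $a_2$ is, by Theorem~\ref{thmA}, an element $\chi_\epsilon(a_1,a_2)$ of $\QQ_p/\ZZ_p$. The following is our main result.

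\begin{introtheorem}[Proposition~\ref{prop:right}, Theorems~\ref{thm:main} and~\ref{thm:general}]\label{thmB}
Let $A_1,A_2$ have good reduction, and put $\widehat\K=\varprojlim\K/p^n$.
\begin{enumerate}
\item The group $\Delta$ is finite, and $\chi_\epsilon$ vanishes on all symbols if and only if $\epsilon\in\F$.
\item Suppose that $A_i$ is the Jacobian of a curve $C_i$ with good reduction and a rational point. Then $\chi$ is a perfect pairing of finite groups
\[
\Delta_e\times\widehat\K\longrightarrow\QQ_p/\ZZ_p .
\]
\item In general $\widehat\K$ is finite, and $\chi$ identifies its dual with a subgroup of $\Delta$ containing $\Delta_e$. If $\Hom_k(A_{1,k},A_{2,k})=0$, then $\Delta_e=\Delta$, and the pairing is again perfect.
\end{enumerate}
\end{introtheorem}

The group $\K$ is divisible by all primes other than $p$ \cite[Theorem~3.5]{RS}. Hence $\widehat\K$ is the quotient of $\K$ by its maximal divisible subgroup.

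The main difficulty is to show that every character of $\widehat\K$ is of the form $\chi_\epsilon$. The Merkurjev--Suslin theorem attaches to such a character a class in $H^1(K,T^*(1))$, and one has to prove that this class is exponential. By duality, this amounts to the next statement.

\begin{introtheorem}[Theorem~\ref{thm:regulator}]\label{thmC}
Let $X=C_1\times C_2$ be as in Theorem~\ref{thmB}(2). A class in $H^3(X,\QQ_p(2))=H^1(K,H^2(X_{\ol K},\QQ_p(2)))$ is supported on a curve if and only if it lies in $H^1_g$.
\end{introtheorem}

Elements of $K_1(X)$ are hard to construct. We use instead $\ZZ_p$-linear relations among points of a curve, which are plentiful because $p$-adic Jacobians have finite rank. Such relations allow us to combine small triangles on $X$ into classes supported on a curve. Their periods are iterated integrals, and the algebraic independence of these integrals shows that we obtain the whole image of the Bloch--Kato exponential.

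Theorem~\ref{thmB} turns questions on zero-cycles into questions on Breuil--Kisin modules. For instance, Raynaud's exactness theorem gives $\widehat\K=0$ when $e_K<p-1$ (Corollary~\ref{cor:first}). For large fields we find the following.

\begin{introtheorem}[Theorem~\ref{thm:growth}, Corollary~\ref{cor:cycle}]\label{thmD}
Suppose that $A_1$ and $A_2$ have good, non-ordinary reduction. There are a finite extension $K_1/K$ and constants $c,c'>0$ such that, for all finite $L/K_1$,
\[
c\,[L:\QQ_p]\le\dim_{\FF_p}K(L;A_1,A_2)/p\le c'\,[L:\QQ_p].
\]
If $A_i$ is the Jacobian of a pointed curve $C_i$, then the cycle class map $\varprojlim\CH_0/p^n\to H^4(-,\ZZ_p(2))$ of $(C_1\times C_2)_L$ is not injective once $[L:K_1]$ is large.
\end{introtheorem}

This confirms both of the suspicions of \cite{CGM} recalled above.

\begin{remark*}
We compare these results with earlier work.
\begin{enumerate}
\item The finiteness of $\widehat\K$ is a case of conjectures of Colliot-Th\'el\`ene and of Raskind and Spiess. It is proved in \cite{RS} for ordinary reduction, and in \cite{GL} for elliptic curves of which at most one is supersingular. Hiranouchi \cite{Hir} recently showed that the Galois symbol modulo $p$ can fail to be injective for the square of a supersingular elliptic curve. His argument compares the images of the symbols modulo $p$ and $p^2$.
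\item Gazaki \cite{Gaz}, building on Saito and Sato \cite{SS2}, related the annihilator of the Galois symbol to homomorphisms of finite flat group schemes. This corresponds to the torsion classes $\epsilon$ in Theorem~\ref{thmB}(1). The kernel of the Galois symbol is detected by the non-torsion classes.
\item Theorem~\ref{thmA} resembles the duality of Bhatt and Lurie for $F$-gauges over $\ZZ_p$ \cite{Bha}, but it concerns a different exact structure and its proof is independent of theirs. Our use of the Merkurjev--Suslin theorem is Bloch's method, for which see \cite[\S2]{CT}. The relation between $H^1_g$ and classes supported in codimension one was studied by Saito and Sato \cite{SS1}. Exploiting the independence of iterated integrals is an idea of M.~Kim \cite{KimM}, and their realization in relative homology goes back to Beilinson.
\item We prove nothing about bad reduction or about three or more factors. For general abelian varieties whose reductions share an isogeny factor, we do not determine where the dual of $\widehat\K$ lies between $\Delta_e$ and $\Delta$.
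\end{enumerate}
\end{remark*}

\subsection*{Outline} Section~\ref{sec:background} collects the results that we quote, together with some preliminary lemmas. Theorem~\ref{thmA} is proved in Section~\ref{sec:duality}. In Section~\ref{sec:symbols} we define $\chi_\epsilon$ and embed $\Delta_e$ in the dual of $\widehat\K$. Section~\ref{sec:cycles} contains the proofs of Theorems~\ref{thmC} and~\ref{thmB}. The applications, including Theorem~\ref{thmD}, are in Section~\ref{sec:applications}.

\section{Background and preliminary results}\label{sec:background}

The letters $q$ and $m$ denote powers of $p$. For an abelian group $B$, we write $B\{p\}$ for its $p$-primary torsion, $\widehat B=\varprojlim B/q$, and $B^\star$ for the group of homomorphisms $B\to\QQ_p/\ZZ_p$ of finite order. The cyclotomic character has Hodge--Tate weight $1$. Cohomology of $\oh_K$-schemes is flat cohomology. The symbol $\pm$ stands for a universal sign, which plays no role.

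\subsection{Bloch--Kato groups}\label{ss:BK}

Let $V$ be a de Rham representation of $G_K$. We use the following facts from \cite[\S3]{BK}.
\begin{itemize}
\item The map $\exp:\Ddr(V)\to H^1(K,V)$ is functorial. Its image is $H^1_e(K,V)$ and its kernel is the $\QQ_p$-vector space
\[
\mathcal Z(V)=\Dcr(V)^{\varphi=1}+\Fil^0\Ddr(V).
\]
\item One has $H^1_f/H^1_e\simeq\Dcr(V)/(1-\varphi)$. For crystalline $V$, this isomorphism sends an extension to the class of the associated extension of $\varphi$-modules.
\item Under Tate duality, the orthogonal complements of $H^1_f(K,V)$ and $H^1_g(K,V)$ are $H^1_f(K,V^*(1))$ and $H^1_e(K,V^*(1))$.
\item One has $\dim H^1_f=\dim H^0+\dim_{\QQ_p}\Ddr(V)/\Fil^0$, and $H^1_f$ is right exact on crystalline representations.
\end{itemize}
For a lattice $T\subset V$, the groups $H^1_e(K,T)$ and $H^1_f(K,T)$ are the inverse images of their rational counterparts.

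\subsection{$p$-divisible groups and Breuil--Kisin modules}\label{ss:BT}

The functor $T_p$ is an equivalence from $p$-divisible groups over $\oh_K$ to crystalline lattices with weights in $\{0,1\}$ \cite{Tat,Kis}. Put $\G(\oh_K)=\varprojlim\G(\oh_K/q)$. If $\G(k)$ is finite, the Kummer map is an isomorphism
\begin{equation}\label{eq:kummer}
\kappa:\G(\oh_K)\xrightarrow{\ \sim\ }H^1_f(K,T_p\G).
\end{equation}
Indeed, it is an injection into $H^1(K,T_p\G)$ with torsion-free cokernel. Rationally it is the exponential \cite[Example~3.10.1]{BK}, and $H^1_e=H^1_f$ in this case. For the $p$-divisible group of an abelian scheme $\mathcal A$, the source of \eqref{eq:kummer} is $\widehat{\mathcal A(K)}$.

\begin{lemma}\label{lem:Lie}
Let $\G'\to\G\xrightarrow{f}\G''$ be a complex of $p$-divisible groups over $\oh_K$ which is short exact on Tate modules. If $f$ is surjective on Lie algebras, the complex is short exact.
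\end{lemma}

\begin{proof}
On connected parts, $f$ is a formally smooth homomorphism of formal Lie groups. It is therefore an epimorphism, and its kernel is a formal Lie group. Multiplication by $p$ is finite on this kernel, so the kernel is $p$-divisible. On \'etale quotients, $f$ is surjective on Tate modules, so it is again an epimorphism with $p$-divisible kernel. By the snake lemma, the same holds for $f$. The map $\G'\to\ker f$ is an isomorphism by Tate's theorem.
\end{proof}

Let $\mathfrak S=W(k)[[u]]$, and let $E(u)$ be the Eisenstein polynomial of a uniformizer. There is a covariant equivalence, exact in both directions, between $p$-divisible groups over $\oh_K$ and free Breuil--Kisin modules of height $\le1$. There is a compatible one between finite flat group schemes killed by $p$ and free $k[[u]]$-modules of height $\le1$. See \cite{Kis} for $p>2$, and \cite{KimW,Lau} in general. Two such group schemes have isomorphic generic fibres if their modules become isomorphic after inverting $u$; more precisely, the morphisms of generic fibres are the morphisms of \'etale $\varphi$-modules \cite{Bre,KimW}.

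Let $\Em,\Em'$ be the modules of $\G,\G'$, with linearized Frobenius maps $\Phi,\Phi'$. An extension of $\Em$ by $\Em'$ is given by a matrix $\left(\begin{smallmatrix}\Phi'&C\\0&\Phi\end{smallmatrix}\right)$ with $C\in\Hom(\varphi^*\Em,\Em')$. It has height $\le1$ exactly when $E\,\Phi'^{-1}C\Phi^{-1}$ is integral. Calling $\mathcal Y$ the module of such $C$, we get
\begin{equation}\label{eq:extBK}
\Ext^1_{\oh_K}(\G,\G')=\mathcal Y\big/\{\Phi'\varphi^*\nu-\nu\Phi:\nu\in\Hom(\Em,\Em')\}.
\end{equation}

\begin{lemma}\label{lem:Y}
The module $\mathcal Y/p$ consists of the elements $C\in\Hom(\varphi^*\Em,\Em')/p$ such that $u^{e_K}\Phi'^{-1}C\Phi^{-1}$ is integral. The functor $\Ext^1_{\oh_K}(\G,\G')$ turns admissible monomorphisms in $\G$, and admissible epimorphisms in $\G'$, into surjections.
\end{lemma}

\begin{proof}
The cokernels of $\Phi$ and $\Phi'$ are free over $\oh_K$. In suitable bases of their sources and targets, both maps are thus block diagonal, with blocks $1$ and $E$. Then $\mathcal Y$ consists of the matrices whose lower right block is divisible by $E$. This gives the first claim. It also gives
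\[
\mathcal Y=\Phi'\Hom(\varphi^*\Em,\varphi^*\Em')+\Hom(\Em,\Em')\Phi,
\]
which implies the second.
\end{proof}

\subsection{De Rham local systems}\label{ss:local}

Let $\Gamma$ be a smooth, proper, geometrically connected curve over $K$, with a rational point $b$. Let $\mathcal L$ be a $\QQ_p$-local system on $\Gamma$ whose stalk $\mathcal L_b$ is de Rham. We need three results.
\begin{enumerate}
\item[(L1)] (Liu--Zhu \cite{LZ}) The local system $\mathcal L$ is de Rham. It gives a filtered vector bundle with connection $\Ddr(\mathcal L)$ on $\Gamma$, whose fibre at $x\in\Gamma(K)$ is $\Ddr(\mathcal L_x)$. This construction is exact and compatible with tensor products and duals.
\item[(L2)] (Scholze \cite{Sch}) The horizontal global sections of $\Ddr(\mathcal L)$ form a $K$-vector space of dimension $\dim H^0(\Gamma_{\ol K},\mathcal L)$.
\item[(L3)] (Shimizu \cite{Shi}; see also \cite{Bet}) For $x\in\Gamma(K)$ close to $b$, parallel transport $\Ddr(\mathcal L_b)\to\Ddr(\mathcal L_x)$ comes from an isomorphism of $(\varphi,N,G_K)$-modules. In particular it preserves $\Dcr^{\varphi=1}$.
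\end{enumerate}

\subsection{Symbols and Bloch's method}\label{ss:Bloch}

The group $K(K;A_1,A_2)$ is the quotient of $\bigoplus_{L/K}A_1(L)\otimes A_2(L)$ by two kinds of relations. The first are the projection formulas for norms, in either variable. The second are the Weil relations
\[
\sum_{x}\operatorname{ord}_x(f)\,\{g_1(x),g_2(x)\}_{K(x)/K}=0,
\]
where $f$ is a nonzero function on a smooth proper connected $K$-curve $C$ and $g_i:C\to A_i$ are morphisms. For pointed curves $C_i$ with Jacobians $J_i$ one has \cite[Corollary~2.4.1]{RS}
\begin{equation}\label{eq:RS}
\CH_0(C_1\times C_2)=\ZZ\oplus J_1(K)\oplus J_2(K)\oplus K(K;J_1,J_2).
\end{equation}

Let $X$ be a smooth projective surface over $K$, and let $Z\subset X$ be a reduced curve with components $Z_i$. By purity,
\begin{equation}\label{eq:purity}
H^3_Z(X,\mu_q^{\otimes2})=\Big\{f\in\bigoplus_i K(Z_i)^\times/q:\ \dv f\equiv0\bmod q\Big\}.
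\end{equation}
If $f$ maps to zero in $H^3(X,\mu_q^{\otimes2})$, it is the residue of a class in $H^2(K(X),\mu_q^{\otimes2})$. By \cite{MS}, it is then the tame symbol of an element of $K_2(K(X))$, modulo $q$-th powers. Consequently $f\mapsto q^{-1}\dv f$ induces a surjection
\begin{equation}\label{eq:Bloch}
NH^3(X,\QQ_p/\ZZ_p(2))\twoheadrightarrow\CH_0(X)\{p\},
\end{equation}
where $NH^3$ denotes the subgroup of $H^3$ of classes supported on a curve. Poincar\'e and Tate duality identify the dual of $H^3_Z(X,\mu_q^{\otimes2})\to H^3(X,\mu_q^{\otimes2})$ with the restriction $H^3(X,\mu_q)\to H^3(Z,\mu_q)$. All these groups are finite.

\subsection{Flat cohomology of arithmetic surfaces}

For $L/K$ finite, the Kummer sequence gives $H^i(\oh_L,\mu_q)=0$ for $i\ge2$. For a smooth proper connected curve $D$ over $k$ it gives $H^3(D,\mu_q)=\ZZ/q$, compatibly in $q$.

\begin{lemma}\label{lem:H3}
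Let $\mathcal C$ be a regular, proper, flat curve over $\oh_K$, and let $D_i$ be the normalized components of its reduced special fibre. Then $H^3(\mathcal C,\mu_q)\to\bigoplus_iH^3(D_i,\mu_q)$ is injective.
\end{lemma}

\begin{proof}
Let $R$ be the strict henselization of $\oh_K$. By a theorem of Artin \cite[Corollaire~3.2]{Gro}, $H^i(\mathcal C_R,\mathbb G_m)=0$ for $i\ge2$. Hence $H^3(\mathcal C,\mu_q)=H^1(k,\Pic(\mathcal C_R)/q)$. The map of the lemma is induced by the multidegree, a surjection of $\Pic(\mathcal C_R)$ onto the free abelian group on the geometric components. If $P^0$ is its kernel, it suffices to show that $\mathrm{Frob}-1$ is surjective on $P^0/q$.

On the $p$-adic completion of $\mathcal C$, the $q$-th power map is an isomorphism from $1+p^2\oh$ to $1+p^2q\oh$, and the same holds after finite unramified base change. So $P^0/q$ is a quotient of the group of line bundles of multidegree zero on $\mathcal C_R\otimes\ZZ/p^2q$. This group has a finite filtration. One graded piece is $\Pic^0$ of the reduced geometric special fibre, and the others are quotients of coherent cohomology groups extended to $\ol k$. Lang's theorem applies to each piece.
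\end{proof}

\section{Duality for crystalline lattices}\label{sec:duality}

Let $\Cris^+$ be the abelian category of finitely generated $\ZZ_p$-modules $M$ with a continuous action of $G_K$ such that $M[1/p]$ is crystalline. It contains all finite modules of $p$-power order. For modules killed by $p$, the next lemma is a weak form of the lifting theorem of Emerton and Gee \cite{EG}.

\begin{lemma}\label{lem:cover}
Every object $M$ of $\Cris^+$ is a quotient of a crystalline lattice.
\end{lemma}

\begin{proof}
Suppose first that $M$ is finite. Induction along unramified extensions preserves crystalline lattices, so we may replace $K$ by a finite unramified extension. If $M$ is simple, we may thus assume that $G_K$ acts through a cyclic group of order prime to $p$. After extending coefficients, $M$ is a sum of characters. Each of them lifts to a product of a power of a Lubin--Tate character and an unramified character.

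Next let $0\to M'\to M\to M''\to0$ be exact and killed by $q$, with surjections $T'\to M'$ and $T''\to M''$ from crystalline lattices. Twist $T'$ by a large power of the cyclotomic character which is trivial modulo $q$, so that $\Hom(T'',T')$ has all its weights $\ge2$. For this lattice $H^1_f=H^1$ over every finite extension of $K$, by \S\ref{ss:BK}.

The module $M$ defines a class in $H^1(K,\Hom(T'',M'))$. The obstruction to lifting it to $\Hom(T'',T')$ lies in $H^2(K,\Lambda)$, where $\Lambda=\Hom(T'',\ker(T'\to M'))$. The inertia invariants of $\Hom(\Lambda,\mu_{p^\infty})$ are finite. So corestriction from a large unramified extension is zero on $H^0(-,\Hom(\Lambda,\mu_{p^\infty}))$, and by duality restriction kills $H^2(K,\Lambda)$. Over that extension we obtain a crystalline extension of $T''$ by $T'$ which maps onto $M$. Induction on the length settles the finite case.

In general, let $q$ kill the torsion of $M$, and choose a surjection $T\to M/q$ from a crystalline lattice. The fibre product $M\times_{M/q}T$ is torsion-free, is isogenous to $M\oplus T$, and maps onto $M$.
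\end{proof}

Since $\Cris$ is closed under subobjects in $\Cris^+$, the lemma implies that $D^b(\Cris)\to D^b(\Cris^+)$ is an equivalence \cite[\S12]{Kel}. From now on, $\Ext$ without a subscript is computed in either category. Iterated connecting homomorphisms give maps $\Ext^i(T,M)\to H^i(K,\Hom(T,M))$ for $T\in\Cris$. They carry Yoneda products to cup products, up to sign.

\begin{lemma}\label{lem:finite}
If $M$ is finite, these maps are isomorphisms.
\end{lemma}

\begin{proof}
They form a morphism of $\delta$-functors in $T\in\Cris$, which is bijective in degree $0$. It suffices to show that on each side every class of positive degree dies under some surjection $T_0\to T$ in $\Cris$. For $\Ext$ this follows from Lemma~\ref{lem:cover}.

A cohomology class dies on an open subgroup $H\subset G_K$. Let $q$ kill $M$, and put $P=T\otimes\ZZ/q[G_K/H]$. By Shapiro's lemma the class dies in $\Hom(P,M)$. Take for $T_0$ a crystalline lattice mapping onto $T\times_{T/q}P$.
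\end{proof}

We write $\beta_q\in\Ext^1(T/q,T)$ for the class of $0\to T\xrightarrow qT\to T/q\to0$.

\begin{theorem}\label{thm:duality}
Let $T\in\Cris$ and $V=T[1/p]$. Then $\Ext^i(\ZZ_p,T)=0$ for $i>3$, and the classes $\beta_q$ induce isomorphisms
\[
H^1(K,V/T)\big/\operatorname{im}H^1_f(K,V)\simeq\Ext^2(\ZZ_p,T),\qquad H^2(K,V/T)\simeq\Ext^3(\ZZ_p,T).
\]
The pairings of Theorem~\ref{thmA} are perfect. The kernel of $\Ext^2(\ZZ_p,T)\to H^2(K,T)$ is divisible, of corank $\dim H^1_f(K,V^*(1))$.
\end{theorem}

\begin{proof}
A class in $\Ext^2(\ZZ_p,T)$ is the boundary of some $x\in H^1_f(K,T'')$, for an exact sequence $0\to T\to T'\to T''\to0$ in $\Cris$. A multiple of $x$ lifts to $H^1_f(K,T')$, by right exactness of the rational $H^1_f$. So $\Ext^2$ is torsion, and hence so is $\Ext^i$ for all $i\ge2$. Lemma~\ref{lem:finite} gives, in the limit over $q$, exact sequences
\[
0\to\Ext^i(\ZZ_p,T)\otimes\QQ_p/\ZZ_p\to H^i(K,V/T)\to\Ext^{i+1}(\ZZ_p,T)\{p\}\to0 .
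\]
The stated isomorphisms and the vanishing follow. In particular $\Ext^3(\ZZ_p,\ZZ_p(1))=\QQ_p/\ZZ_p$, by the invariant map.

Let $i\in\{2,3\}$. Write a class in $\Ext^i(\ZZ_p,T)$ as $\beta_q\circ y$ with $y\in H^{i-1}(K,T/q)$. Since $\beta_q$ is natural on $D^b(\Cris)$, for $\alpha\in\Ext^{3-i}(T,\ZZ_p(1))$ we have
\begin{equation}\label{eq:Tate}
\alpha\circ\beta_q\circ y=\pm\inv_K(\alpha\cup y).
\end{equation}
Here $\alpha$ runs through $H^1_f(K,T^*(1))$ or $H^0(K,T^*(1))$. Thus perfectness follows from Tate duality and \S\ref{ss:BK}. The cases $i\in\{0,1\}$ follow by applying the exact anti-equivalence $T\mapsto T^*(1)$.

Finally, the map to $H^2(K,T)$ is induced by the boundary map on $H^1(K,V/T)$. Its kernel is therefore $(H^1(K,T)/H^1_f(K,T))\otimes\QQ_p/\ZZ_p$.
\end{proof}

\section{The exactness defect and symbols}\label{sec:symbols}

Let $\mathcal A_1,\mathcal A_2$ be abelian schemes over $\oh_K$ with generic fibres $A_1,A_2$. We put
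\[
\G_i=\mathcal A_i[p^\infty],\quad \G'=\mathcal A_2^t[p^\infty],\quad T_i=T_p\G_i,\quad T'=T_p\G'=T_2^*(1),\quad T=T_1\otimes T_2,
\]
and write $V_i$, $V$ for the rational representations. A class $\epsilon\in\Ext^1(T_1,T')=H^1_f(K,T^*(1))$ determines a lattice $T_\epsilon$ and a complex $\G'\to\G_\epsilon\to\G_1$. By Tate's theorem, $\F=\Ext^1_{\oh_K}(\G_1,\G')$ is a $\ZZ_p$-submodule of $H^1_f(K,T^*(1))$. We define $\Delta$ and $\Delta_e$ as in the introduction, and put $\F_e=\F\cap H^1_e(K,T^*(1))$.

\subsection{The trilinear form}

\begin{definition}
Let $L/K$ be finite and $a_i\in A_i(L)$. View $\kappa(a_1)$ in $\Ext^1(\ZZ_p,T_1)$ and $\kappa(a_2)$ in $\Ext^1(T',\ZZ_p(1))$, both over $L$. We set
\[
\chi_\epsilon(a_1,a_2)=\kappa(a_2)\circ\epsilon\circ\kappa(a_1)\in\Ext^3(\ZZ_p,\ZZ_p(1))=\QQ_p/\ZZ_p .
\]
\end{definition}

Up to sign, this is the pairing of $\epsilon$ with the cup product $\kappa(a_1)\cup\kappa(a_2)\in\Ext^2(\ZZ_p,T)$ considered in \cite{CGM}.

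\begin{proposition}\label{prop:right}
Let $r_2$ be the $p$-rank of the reduction of $A_2$.
\begin{enumerate}
\item If $\epsilon\in\F$, then $\G_\epsilon(\oh_L)\to\G_1(\oh_L)$ is surjective for all $L$, and $\chi_\epsilon=0$.
\item If $\chi_\epsilon$ vanishes on $A_1(L)\times A_2(L)$ for one field $L$ with $[k_L:\FF_p]>r_2$, then $\epsilon\in\F$.
\item The group $\Delta$ is finite.
\end{enumerate}
\end{proposition}

\begin{proof}
No eigenvalue of Frobenius on the \'etale quotients of $\G'$, $\G_1$ or $\G_\epsilon$ is a root of unity. So \eqref{eq:kummer} applies to these groups over every $L$. By Theorem~\ref{thm:duality} for $T'$, the form $\chi_\epsilon$ vanishes over $L$ if and only if $\epsilon\circ\kappa(a_1)=0$ for all $a_1$. By the long exact sequence of $\Ext$, this says that $\G_\epsilon(\oh_L)\to\G_1(\oh_L)$ is surjective.

If $\epsilon\in\F$, this map is surjective on connected parts by formal smoothness. It is surjective on \'etale quotients because $H^1(k_L,\G'^{\text{\'et}})=0$. This proves (1).

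Conversely, suppose that the map is surjective. The kernel of $\G_\epsilon^{\text{\'et}}\to\G_1^{\text{\'et}}$ is $p$-divisible of height $r_2$. By the snake lemma, the cokernel of $\G^0_\epsilon(\oh_L)\to\G_1^0(\oh_L)$ is generated by $r_2$ elements. Reduction modulo $\mathfrak m_L^2$ maps it onto the cokernel of $\Lie\G_\epsilon\otimes k_L\to\Lie\G_1\otimes k_L$. The latter is a $k_L$-vector space, so it vanishes. Lemma~\ref{lem:Lie} now gives (2).

For such an $L$, the finitely generated $\ZZ_p$-module $\Delta$ embeds in $\Hom_{\ZZ_p}(\G_1(\oh_L)\otimes\G_2(\oh_L),\QQ_p/\ZZ_p)$, which is torsion. This gives (3).
\end{proof}

We need a formula at finite level. Choose $m$ with $m\epsilon\in\F$. The lattice $T_{m\epsilon}$ is the sublattice $T'+mT_\epsilon$ of $T_\epsilon$. Its projection $\pi$ to $T_1$ sends $t'+mt$ to the image of $t$. The map
\[
r:T_{m\epsilon}\longrightarrow T_{m\epsilon}/mT_\epsilon=T'/m
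\]
defines a retraction of $\G_{m\epsilon}[m]$ onto $\G'[m]$ over the generic fibre.

\begin{lemma}\label{lem:formula}
Let $\tilde a_1\in\G_{m\epsilon}(\oh_L)$ lift the image of $a_1$ in $\G_1(\oh_L)$. Then
\[
\chi_\epsilon(a_1,a_2)=\pm\inv_L\big(r\kappa(\tilde a_1)\cup\kappa(a_2)\big).
\]
In particular, $\chi_\epsilon$ satisfies both projection formulas.
\end{lemma}

\begin{proof}
The extension $\epsilon\circ\pi$ is $T_\epsilon\times_{T_1}T_{m\epsilon}$. The map $(t,s)\mapsto s-mt$ sends it to $T'$, lifts $r$, and restricts to $-m$ on $T'$. Hence $\epsilon\circ\pi=-\beta_m\circ r$. Compose with $\kappa(\tilde a_1)$ and use \eqref{eq:Tate}. The projection formulas follow from those for the cup product.
\end{proof}

\subsection{Weil reciprocity}

Put $\mathcal P=\mathcal A_1\times\mathcal A_2$. Let $\xi_i\in H^1(\mathcal P,\G_i[q])$ be the class of the torsor given by multiplication by $q$ on $\mathcal A_i$. For $\epsilon\in\F$, let $\partial_\epsilon$ be the boundary map of $0\to\G'[q]\to\G_\epsilon[q]\to\G_1[q]\to0$. Using the Weil pairing, define
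\[
\omega_q(\epsilon)=\partial_\epsilon(\xi_1)\cup\xi_2\in H^3(\mathcal P,\mu_q).
\]
These classes are additive in $\epsilon$ and compatible in $q$. On the generic fibre they equal $\pm\epsilon\cup\xi_1\cup\xi_2$.

\begin{lemma}\label{lem:vanish}
Let $\epsilon\in\F_e$. Then $\omega_q(\epsilon)$ pulls back to zero
\begin{enumerate}
\item on every regular proper flat $\oh_K$-curve $\mathcal C$ mapping to $\mathcal P$;
\item on every reduced proper $K$-curve $Z$ mapping to $\mathcal P_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \S\ref{ss:BK} and Dieudonn\'e theory, a multiple of $\epsilon$ splits over $k$. Let $D$ be a smooth proper connected curve over $k$ mapping to $\mathcal P$. The classes $\omega_q(\epsilon)|_D$ form a torsion element of $\varprojlim H^3(D,\mu_q)=\ZZ_p$, so they vanish. Lemma~\ref{lem:H3} gives (1).

For (2), let $S$ be the singular locus of $Z$, and let $\tilde S$ be its reduced preimage in the normalization $\tilde Z$. Let $\mathcal S,\tilde{\mathcal S}$ be the spectra of their rings of integers. Choose a regular proper model $\mathcal C$ of $\tilde Z$ which maps to $\mathcal P$. Consider the homotopy fibre $R$ of
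\[
R\Gamma(\mathcal C,\mu_q)\oplus R\Gamma(\mathcal S,\mu_q)\longrightarrow R\Gamma(\tilde{\mathcal S},\mu_q).
\]
The same construction for the generic fibres computes $R\Gamma(Z,\mu_q)$. So the pullback from $\mathcal P$ to $Z$ factors through $H^3(R)$. Since $H^2(\tilde{\mathcal S},\mu_q)=H^3(\mathcal S,\mu_q)=0$, this group injects into $H^3(\mathcal C,\mu_q)$, and (1) applies.
\end{proof}

\begin{proposition}\label{prop:inject}
For $\epsilon\in H^1_e(K,T^*(1))$, the form $\chi_\epsilon$ satisfies the Weil relations. It thus defines an injection $\Delta_e\hookrightarrow\K^\star$.
\end{proposition}

\begin{proof}
Take $m$ and $r$ as above. For an $\oh_K$-scheme $S$, write $H^i_s(S,-)$ for cohomology with supports in the special fibre, and $\partial:H^{i-1}(S_K,-)\to H^i_s(S,-)$ for the boundary map. Let $j$ be the inclusion of the generic fibre. The retraction $r$ gives a morphism of two-term complexes
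\[
\big[\G'[m]\to\G_{m\epsilon}[m]\big]\longrightarrow\big[\G'[m]\to Rj_*j^*\G'[m]\big].
\]
We obtain maps $\partial':H^1(S,\G_1[m])\to H^2_s(S,\G'[m])$, functorial in $S$. Up to sign, they lift $\partial_{m\epsilon}$, and they send the image of $\tilde\xi\in H^1(S,\G_{m\epsilon}[m])$ to $\partial(r\tilde\xi)$.

Put $\theta=\partial'(\xi_1)\cup\xi_2\in H^3_s(\mathcal P,\mu_m)$. Its pullback along $(a_1,a_2)\in\mathcal P(\oh_L)$ is $\pm\partial(r\kappa(\tilde a_1)\cup\kappa(a_2))$. Moreover, $\partial$ is injective on $H^2(L,\mu_m)$.

Let $g=(g_1,g_2):C\to\mathcal P_K$ be a morphism from a smooth proper curve, and extend it to a regular proper model $\mathcal C$. The image of $g^*\theta$ in $H^3(\mathcal C,\mu_m)$ is $\pm g^*\omega_m(m\epsilon)$, which is zero by Lemma~\ref{lem:vanish}. So $g^*\theta=\partial\alpha$ for some $\alpha\in H^2(C,\mu_m)$. By Lemma~\ref{lem:formula},
\[
\chi_\epsilon(g_1(x),g_2(x))=\pm\inv_{K(x)}\alpha(x)
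\]
for all closed points $x\in C$. A Brauer class pairs trivially with principal divisors, and this is the Weil relation. Injectivity is Proposition~\ref{prop:right}.
\end{proof}

\section{Zero-cycles on a product of curves}\label{sec:cycles}

Until the end of \S\ref{ss:count}, $C_1$ and $C_2$ are smooth, projective, geometrically connected curves with good reduction, with points $b_i\in C_i(K)$. We take $A_i=J_i$, their Jacobians, and put $X=C_1\times C_2$ and $b=(b_1,b_2)$. Let $Y$ be the special fibre of the product of the smooth models.

Fix a curve $\Gamma\subset X$ through $b$, with smooth special fibre, cut out by a section of a high power of $\oh(b_1)\boxtimes\oh(b_2)$. It exists by \cite{Poo} and lifting of the equation. By the Lefschetz theorem, $\Gamma$ and its special fibre are geometrically connected, and $\pi_1(\Gamma_{\ol K})$ maps onto $T_1\oplus T_2$. We write $x=(x_1,x_2)$ for points of $\Gamma$.

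A \emph{standard curve} is a finite union of $\Gamma$ and of fibres of the two projections of $X$ over closed points.

\subsection{Abelian integrals}

Let $t\in K(\Gamma)$ be a local parameter at $b$. We use two independence statements.
\begin{enumerate}
\item[(I1)] Let $L/K$ be finite, and let $\sigma$ run over the $\QQ_p$-embeddings $L\to\ol K$. A convergent power series in variables $t_\sigma$ which vanishes at $(\sigma(a))_\sigma$ for all small $a\in L$ is zero. Indeed, the $\sigma(a)$ are obtained from $\QQ_p$-coordinates of $a$ by an invertible linear substitution.
\item[(I2)] (Kolchin--Ostrowski \cite{Kol}) Let $y_1,\dots,y_n\in\ol K((t))$. If the $dy_i$ are rational differentials on $\Gamma_{\ol K}$, linearly independent modulo exact ones, then the $y_i$ are algebraically independent over $\ol K(\Gamma)$.
\end{enumerate}

For $x\in\Gamma(L)$, let $\ell(x)\in\Lie(\operatorname{Jac}\Gamma)_L$ and $\ell_i(x)\in\Lie(J_i)_L$ be the logarithms of $x-b$ and $x_i-b_i$. Near $b$, their coordinates are integrals of holomorphic differentials. The coordinates of $\ell_1$ and $\ell_2$ can be taken to be disjoint parts of a system of coordinates of $\ell$.

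\begin{lemma}\label{lem:span}
The vectors $(\ell_1(x)\otimes\ell_2(x),\ell(x))$, for $x\in\Gamma(L)$, span
\[
\big(\Lie(J_1)_L\otimes_{\QQ_p}\Lie(J_2)_L\big)\oplus\Lie(\operatorname{Jac}\Gamma)_L
\]
over $\QQ_p$.
\end{lemma}

\begin{proof}
By (I1), a linear form which kills these vectors gives an identity
\[
\sum_{\sigma,\sigma'}B_{\sigma,\sigma'}\big(\ell_1^\sigma(t_\sigma),\ell_2^{\sigma'}(t_{\sigma'})\big)+\sum_\sigma c_\sigma\big(\ell^\sigma(t_\sigma)\big)=0,
\]
with $\ol K$-bilinear forms $B_{\sigma,\sigma'}$ and $\ol K$-linear forms $c_\sigma$. For each $\sigma$, the coordinates of $\ell^\sigma$ are algebraically independent, by (I2) for the conjugate curve. Different $\sigma$ involve different variables. So all the $B_{\sigma,\sigma'}$ and $c_\sigma$ vanish.
\end{proof}

\begin{lemma}\label{lem:torsion}
Let $z$ be a zero-cycle on $X$ of degree zero with trivial Albanese image. There are a standard curve $Z$ containing its support and a power $m$ of $p$ such that $mz\in q\CH_0(Z)$ for all $q$.
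\end{lemma}

\begin{proof}
We must show that $z$ vanishes in $\mathcal B=\varinjlim_Z\widehat{\CH_0(Z)}\otimes\QQ$, where $Z$ runs over standard curves. For $y_i\in C_i(L)$, let $[y_1,y_2]\in\mathcal B$ be the push-forward from $X_L$ of
\[
(y_1,y_2)-(y_1,b_2)-(b_1,y_2)+(b_1,b_2).
\]
The logarithm identifies $\widehat{J_i(L)}\otimes\QQ$ with $\Lie(J_i)_L$, and the points $y_i-b_i$ span this space by Lemma~\ref{lem:span}. Using the fibres of the two projections, we see that $[y_1,y_2]$ is given by a $\QQ_p$-linear map on $\Lie(J_1)_L\otimes_{\QQ_p}\Lie(J_2)_L$.

If $\sum n_x\ell(x)=0$ with $n_x\in\QQ_p$, then $\sum n_x[x_1,x_2]=0$, as one sees on $\Gamma$, $C_1\times b_2$ and $b_1\times C_2$. By Lemma~\ref{lem:span}, the linear map is zero. So $z$ is equal in $\mathcal B$ to the sum of its projections to $C_1\times b_2$ and $b_1\times C_2$, and these are principal divisors.
\end{proof}

\subsection{Small triangles}

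We write $H_i$ for \'etale homology over $\ol K$ with coefficients in $\QQ_p$, that is, the dual of cohomology. Thus $H_2(X)=\QQ_p(1)^2\oplus V$. For a curve $Z\subset X$ with complement $U$, we have $H_2(X,Z)=H^2(U_{\ol K},\QQ_p(2))$. This is a de Rham representation, by the comparison theorem for smooth varieties.

\begin{proposition}\label{prop:efface}
There is a standard curve $Z$, with geometrically irreducible components and containing fibres of both projections, such that $H^1_e(K,V)$ maps to zero in $H^1(K,H_2(X,Z))$.
\end{proposition}

\begin{proof}
\emph{Step 1: a local system on $\Gamma$.} By a graph of curves we mean a finite graph $\mathbf Z$ with the following labels. Each vertex is a smooth proper curve mapping to $X$. Each edge is a pair of rational points, one on each of its ends, with the same image in $X$. Points are allowed to coincide. This is a diagram of schemes over $X$, and so it has homology $H_i(\mathbf Z)$ and relative homology $H_i(X,\mathbf Z)$. Topologically, each edge is an interval joining its two points. These groups map to $H_i(Z)$ and $H_i(X,Z)$ for any $Z$ containing the image of $\mathbf Z$. They form local systems when the curves and points vary in a smooth proper family.

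For $x\in\Gamma$, let $\mathbf Z_x$ have the four vertices
\[
\Gamma,\qquad h=C_1\times b_2,\qquad v_b=b_1\times C_2,\qquad v_x=x_1\times C_2 .
\]
Join $h$ to $\Gamma$ and to $v_b$ at $b$, join $h$ to $v_x$ at $(x_1,b_2)$, and finally join $v_x$ to $\Gamma$ at $x$. The groups $H_2(X,\mathbf Z_x)$ form a local system $\mathcal H$ on $\Gamma$. Omitting the last edge leaves a tree, and gives a local system $\mathcal E$ with an exact sequence
\begin{equation}\label{eq:H}
0\to\mathcal E\to\mathcal H\to\QQ_p\to0 .
\end{equation}

The fundamental classes of the four curves span $\QQ_p(1)^2\subset H_2(X)$. So the long exact sequence of relative homology shows that $\mathcal E$ is an extension of $H_1(\Gamma)\oplus V_2$ by $V$. Accordingly, it is the sum of two subsystems which meet in $V$.
\begin{itemize}
\item The subtree on $\Gamma,h,v_b$ gives a constant subsystem $M$, an extension of $H_1(\Gamma)$ by $V$. It embeds in $H_2(X,\Gamma\cup h\cup v_b)$, so it is de Rham.
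\item The subtree on $h,v_b,v_x$ gives $\mathcal L_1\otimes V_2$, by the K\"unneth formula.
\end{itemize}
Here $\mathcal L_i$ is the Kummer extension of $\QQ_p$ by $V_i$, whose stalk at $x$ is the first homology of $C_i$ relative to the two points $b_i,x_i$. Excision gives $\mathcal H/M\simeq\mathcal L_2$.

At $x=b$, the constant triangle splits \eqref{eq:H}, and the constant path splits $\mathcal L_1$. Hence all these local systems are de Rham, by (L1).

\emph{Step 2: periods.} Let $\delta$ and $\tau$ be the horizontal analytic sections of $\Ddr(\mathcal H)$ and $\Ddr(\mathcal L_1)$ near $b$ which extend these two splittings. By (L3), $\delta(x)$ and $\tau(x)$ lie in $\Dcr^{\varphi=1}$ for $x\in\Gamma(K)$ close to $b$. On an affine neighbourhood of $b$, choose algebraic sections $s$ of $\Fil^0\Ddr(\mathcal H)$ and $s_1$ of $\Ddr(\mathcal L_1)$, both lifting $1$. Write
\[
s-\delta=P+\tau\otimes Q,\qquad s_1-\tau=R,
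\]
where $P,Q,R$ are analytic functions of $t$ with values in $\Ddr(M)$, $\Ddr(V_2)$, $\Ddr(V_1)$. By construction,
\begin{equation}\label{eq:Z}
P(x)+\tau(x)\otimes Q(x)\in\mathcal Z(\mathcal H_x).
\end{equation}
We have $\nabla s_1=dR$ and $\nabla s=(dP-R\otimes dQ)+s_1\otimes dQ$. Therefore
\begin{equation}\label{eq:ODE}
dR,\quad dQ,\quad dP-R\otimes dQ\quad\text{are rational differentials on }\Gamma .
\end{equation}

The coordinates of $dR$ and $dQ$ are linearly independent modulo exact differentials. To see this, let $\mathcal L$ be the fibre product of $\mathcal L_1$ and $\mathcal H/M$ over $\QQ_p$. A relation $\lambda(dR,dQ)=df$ gives a rational horizontal section of $\Ddr(\mathcal L^*)$, equal to $\lambda$ on $\Ddr(V_1\oplus V_2)$ and to $f$ on $(s_1,s)$. It has no poles, since the connection has none. But $H^0(\Gamma_{\ol K},\mathcal L^*)=\QQ_p$, because $\pi_1(\Gamma_{\ol K})$ maps onto $T_1\oplus T_2$. So $\lambda=0$, by (L2).

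\emph{Step 3: the span of the periods.} We claim that the $\QQ_p$-span of the vectors
\[
\big(P(x),\ \ell_1(x)\otimes Q(x)\big)\in\Ddr(M)\oplus\big(\Lie J_1\otimes_{\QQ_p}\Ddr(V_2)\big),
\]
for $x\in\Gamma(K)$ close to $b$, contains $\Ddr(V)\oplus0$.

Consider a linear form which kills these vectors. Its first component is $\operatorname{Tr}_{K/\QQ_p}\circ\lambda$ for a $K$-linear form $\lambda$ on $\Ddr(M)$, and we must show that $\lambda$ kills $\Ddr(V)$. Apply (I1) as in Lemma~\ref{lem:span}, and then set $t_\sigma=0$ for $\sigma\ne\mathrm{id}$. We find that $I=\lambda(P)$ is a polynomial over $\ol K$ in the coordinates of $\ell_1$ and $Q$.

Let $y_1,\dots,y_n$ consist of the coordinates of $R$ and $Q$, and of a maximal set of coordinates of $\ell_1$ for which the $dy_i$ remain independent modulo exact differentials. By (I2), $\ol K(\Gamma)[y_1,\dots,y_n]$ is a polynomial ring, and it contains $I$. The derivations $\partial_i=\partial/\partial y_i$ of this ring commute with $d/dt$, because $dy_j/dt\in\ol K(\Gamma)$. By \eqref{eq:ODE},
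\[
dI=\sum_{i,j}\lambda_{ij}\,y_i\,dy_j+(\text{a rational differential}).
\]
Here $\lambda_{ij}$ is the matrix of $\lambda$ on $\Ddr(V)$ when $y_i$ is a coordinate of $R$ and $y_j$ a coordinate of $Q$, and $\lambda_{ij}=0$ otherwise. Applying $\partial_i$ shows that $\partial_iI-\sum_j\lambda_{ij}y_j$ is constant. So $\lambda_{ij}=\partial_j\partial_iI$ is symmetric in $i$ and $j$. Since it is supported in one off-diagonal block, it vanishes. This proves the claim.

\emph{Step 4: conclusion.} Choose a finite set $S$ of points $x\ne b$ as in Step~3 which gives the full span. Let $S_1$ consist of $b_1$ and the points $x_1$ for $x\in S$. By Lemma~\ref{lem:span}, there is a finite set $S_2\subset C_2(K)$ containing $b_2$ whose Kummer classes span $H^1_f(K,V_2)$. Put
\[
Z=\Gamma\cup(S_1\times C_2)\cup(C_1\times S_2),\qquad\mathbb H=H_2(X,Z),\qquad\mathbb V_i=H_1(C_i,S_i).
\]
There are maps $\mathcal H_x\to\mathbb H$ for $x\in S$, which agree on $M$. There is also a map $\mathbb V_1\otimes\mathbb V_2\to\mathbb H$, which agrees with them on $\mathcal L_{1,x}\otimes V_2$.

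Let $w\in\Ddr(V)$. By Step~3 there are $n_x\in\QQ_p$ with $\sum n_xP(x)=w$ and $\sum n_x\ell_1(x)\otimes Q(x)=0$. By \eqref{eq:Z},
\[
w+\sum_xn_x\,\tau(x)\otimes Q(x)\in\mathcal Z(\mathbb H).
\]
Expand the $Q(x)$ in a $\QQ_p$-basis of $\Ddr(V_2)$. The sum becomes a sum of terms $\tau'\otimes y$, where $y\in\Ddr(V_2)$ and $\tau'=\sum n'_x\tau(x)$ with $\sum n'_x\ell_1(x)=0$.

The last condition means that the divisor $\sum n'_x(x_1-b_1)$ lifts to a $G_K$-invariant vector of $\mathbb V_1$. This vector equals $\tau'$, since $\Dcr(V_1)^{\varphi=1}=0$. By the choice of $S_2$, the class $\exp(y)$ dies in $H^1(K,\mathbb V_2)$, so $y\in\mathcal Z(\mathbb V_2)$. Hence $\tau'\otimes y\in\mathcal Z(\mathbb H)$. We conclude that $w\in\mathcal Z(\mathbb H)$, which means that $\exp(w)$ dies in $H^1(K,\mathbb H)$.
\end{proof}

\subsection{Classes supported on curves}

By weights and the Hochschild--Serre spectral sequence,
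\[
H^3(X,\QQ_p(2))=H^1(K,\QQ_p(1))^2\oplus H^1(K,V).
\]
Its dual is $H^3(X,\QQ_p(1))=H^1(K,\QQ_p)^2\oplus H^1(K,V^*(1))$. Let $N_Z$ be the image of $H^3_Z(X,\QQ_p(2))$ in $H^3(X,\QQ_p(2))$, and let $N=\bigcup_ZN_Z$. Its orthogonal complement $N^\perp$ consists of the classes which restrict to zero on every curve in $X$.

For $\epsilon\in H^1(K,T^*(1))$, let $\omega(\epsilon)\in H^3(X,\ZZ_p(1))$ be the pullback of $\epsilon\cup\xi_1\cup\xi_2$ along the Abel--Jacobi map $X\to J_1\times J_2$. Its image in $H^1(K,H^2(X_{\ol K},\ZZ_p(1)))$ is $\pm\epsilon$.

\begin{theorem}\label{thm:regulator}
One has $N^\perp=H^1_e(K,V^*(1))$. Equivalently, $N=H^1_g(K,H_2(X))$.
\end{theorem}

\begin{proof}
The subgroup $\F_e$ has finite index in $H^1_e(K,T^*(1))$. So Lemma~\ref{lem:vanish}(2) gives $H^1_e(K,V^*(1))\subseteq N^\perp$, and it remains to bound $\dim N$ from below.

Put $\Lambda=\Pic(Y)/(\Pic C_{1,k}\oplus\Pic C_{2,k})=\Hom_k(J_{1,k},J_{2,k})$, and let $\rho$ be its rank. Tate's theorem \cite{WM} gives $\dim\Dcr(V^*(1))^{\varphi=1}=\rho$, while $\Dcr(V)^{\varphi=1}=0$ by weights. So $\dim H^1_g(K,V)=\dim H^1_e(K,V)+\rho$. It therefore suffices to prove the following two assertions.
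\begin{enumerate}
\item[(a)] For the curve $Z$ of Proposition~\ref{prop:efface}, $N_Z$ contains $H^1(K,\QQ_p(1))^2\oplus H^1_e(K,V)$.
\item[(b)] There is a surjection $N\to\Lambda\otimes\QQ_p$ which kills $N_Z$ for every standard $Z$.
\end{enumerate}

For (a), let $U=X\setminus Z$. A class in the stated subspace dies in $H^1(K,H^2(U_{\ol K},\QQ_p(2)))$. So its restriction to $U$ comes from some $\alpha\in H^2(K,H^1(U_{\ol K},\QQ_p(2)))$. Since $H^2(K,H^1(X_{\ol K},\QQ_p(2)))=0$, the class $\alpha$ is determined by its residues in $H^2(K,\QQ_p(1))$ along the components of $Z$. Our class extends to $X$, so each residue vanishes on an open subset of the corresponding component. Evaluating at a closed point shows that it is zero. Thus $\alpha=0$, and the class lies in $N_Z$.

For (b), send an element $f$ of \eqref{eq:purity} to the class in $\Lambda/q$ of the vertical part of its divisor on the smooth model of $X$. For the tame symbol of an element of $K_2(K(X))$, this vertical part is a principal divisor on $Y$. By \S\ref{ss:Bloch}, we obtain in the limit a well-defined map $\mathrm{sp}:N\to\Lambda\otimes\QQ_p$. Each component of the special fibre of a standard curve has class zero in $\Lambda$. So $\mathrm{sp}$ kills $N_Z$ for standard $Z$.

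Let $D\subset Y$ be an integral curve. Choose an integral curve $Z_1\subset X$ whose closure contains $D$. By weak approximation, there is a function $f_1$ on $Z_1$ whose divisor has vertical part $nD$, with $n>0$. Apply Lemma~\ref{lem:torsion} to the divisor $z$ of $f_1$ on $X$. We get a standard curve $Z$, an integer $m$, and for each $q$ functions $g_q$ on the components of $Z$ with $\dv g_q\equiv-mz\bmod q$. Then $(f_1^m,g_q)$ lies in $H^3_{Z\cup Z_1}(X,\mu_q^{\otimes2})$ and maps to $mnD\in\Lambda/q$. These groups are finite, so $mnD$ is the image of an element of their inverse limit. Hence $\mathrm{sp}$ is surjective.
\end{proof}

\subsection{Proof of the duality for Jacobians}\label{ss:count}

\begin{theorem}\label{thm:main}
For $\K=K(K;J_1,J_2)$, the injection $\Delta_e\to\K^\star$ is an isomorphism.
\end{theorem}

\begin{proof}
We show that $\#\K^\star\le\#\Delta_e$.

First, the restriction $\K^\star\to\K\{p\}^\star$ is injective. Indeed, let $z\in\K$ and fix $q$. By Lemma~\ref{lem:torsion} and \eqref{eq:RS}, we have $mz=mqz'$ for some $m$ and some $z'\in\K$. So $z\in q\K+\K\{p\}$. Using \eqref{eq:RS} again, we get
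\begin{equation}\label{eq:lower}
\#\K^\star\cdot\#J_1(K)\{p\}\cdot\#J_2(K)\{p\}\le\#\CH_0(X)\{p\}^\star .
\end{equation}

Let $N_0\subset H^3(X,\ZZ_p(1))$ be the subgroup of classes which restrict to zero on every curve. The dual of \eqref{eq:Bloch} embeds $\CH_0(X)\{p\}^\star$ into the torsion subgroup of $H^3(X,\ZZ_p(1))/N_0$. The Hochschild--Serre spectral sequence gives an exact sequence
\[
H^2(K,T_1^*(1)\oplus T_2^*(1))\to H^3(X,\ZZ_p(1))\to H^1(K,\ZZ_p)^2\oplus H^1(K,T^*(1)).
\]

Suppose that $\omega\in H^3(X,\ZZ_p(1))$ has a nonzero multiple in $N_0$. By Theorem~\ref{thm:regulator}, and because $H^1(K,\ZZ_p)$ is torsion-free, $\omega$ maps to a pair $(0,\epsilon)$ with $\epsilon\in H^1_e(K,T^*(1))$. Thus $\omega$ differs from $\pm\omega(\epsilon)$ by a class coming from the left-hand group. By Tate duality, that group has order $\#J_1(K)\{p\}\cdot\#J_2(K)\{p\}$. Moreover $\omega(\F_e)\subseteq N_0$, by Lemma~\ref{lem:vanish}(2). Hence
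\[
\#\CH_0(X)\{p\}^\star\le\#\Delta_e\cdot\#J_1(K)\{p\}\cdot\#J_2(K)\{p\}.
\]
Comparison with \eqref{eq:lower} completes the proof.
\end{proof}

Since $\K^\star$ is finite, the groups $\K/q$ are finite and eventually constant, and $\K^\star$ is the dual of $\widehat\K$. This proves Theorem~\ref{thmB}(2).

\subsection{General abelian varieties}

\begin{theorem}\label{thm:general}
Let $A_1,A_2$ be any abelian varieties with good reduction. Every $\chi\in K(K;A_1,A_2)^\star$ equals $\chi_\epsilon$ for a unique $\epsilon\in\Delta$.
\end{theorem}

\begin{proof}
Uniqueness is Proposition~\ref{prop:right}. For existence, choose a smooth curve $\mathcal C_i\subseteq\mathcal A_i$ through the zero section, cut out by hypersurfaces of large degree \cite{Poo}. Let $\mathcal J_i$ be its Jacobian. On each geometric fibre, restriction to the curve is injective on $H^1(\oh)$ and on $H^0(\Omega^1)$, and the map on fundamental groups is surjective. So the kernel of $\mathcal A_i^t\to\mathcal J_i^t$ has no tangent vectors and no points of prime order, and it is trivial. Dualizing, we get an exact sequence of abelian schemes
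\[
0\to\mathcal B_i\to\mathcal J_i\to\mathcal A_i\to0 .
\]
By Lang's theorem and Hensel's lemma, $J_i(L)\to A_i(L)$ is surjective for all $L$.

We now indicate the two abelian varieties in the notation for $\Delta$. The sequence
\[
\Delta(A_1,J_2)\to\Delta(J_1,J_2)\to\Delta(B_1,J_2)
\]
is exact. Indeed, the corresponding sequence of groups $H^1_f=\Ext^1$ is exact, and the second map is surjective on the subgroups $\F$ by Lemma~\ref{lem:Y}. The same holds in the second variable.

By Theorem~\ref{thm:main}, the pullback of $\chi$ to $(J_1,J_2)$ is $\chi_\epsilon$ for some $\epsilon\in\Delta(J_1,J_2)$. It vanishes on $(B_1,J_2)$. By Proposition~\ref{prop:right}, $\epsilon$ maps to zero in $\Delta(B_1,J_2)$, so it comes from some $\epsilon'\in\Delta(A_1,J_2)$. By surjectivity on points, $\chi_{\epsilon'}$ is the pullback of $\chi$ to $(A_1,J_2)$. Repeating the argument in the second variable proves the theorem.
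\end{proof}

If $\Hom_k(A_{1,k},A_{2,k})=0$, then $\Dcr(V^*(1))^{\varphi=1}=0$ by Tate's theorem, so $\Delta_e=\Delta$. Together with Proposition~\ref{prop:inject}, this completes the proof of Theorem~\ref{thmB}.

\section{Applications}\label{sec:applications}

Let $A_1,A_2$ be abelian varieties with good reduction, of dimensions $g_1,g_2$. Put $d=4g_1g_2$, the rank of $T$.

\subsection{Divisibility and generation by rational points}

\begin{corollary}\label{cor:first}
\begin{enumerate}
\item If $e_K<p-1$, then $K(K;A_1,A_2)$ is divisible.
\item If $[k:\FF_p]$ exceeds the $p$-rank of one of the two reductions, then $A_1(K)\otimes A_2(K)\to\widehat\K$ is surjective. This applies over every $K$ when one of the reductions is supersingular.
\end{enumerate}
\end{corollary}

\begin{proof}
If $e_K<p-1$, a complex of finite flat group schemes of $p$-power order over $\oh_K$ is short exact as soon as its generic fibre is \cite[\S3.3]{Ray}. So $\Delta=0$, and Theorem~\ref{thm:general} gives $\K/p=0$. The other primes are covered by \cite[Theorem~3.5]{RS}. For (2), Theorem~\ref{thm:general} and Proposition~\ref{prop:right}(2) show that a character of $\widehat\K$ which kills $A_1(K)\otimes A_2(K)$ is zero.
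\end{proof}

\subsection{Growth in ramified extensions}

\begin{theorem}\label{thm:growth}
Suppose that neither reduction is ordinary. There are a finite extension $K_1/K$ and $c>0$ such that, for all finite $L/K_1$,
\[
c\,[L:\QQ_p]\le\dim_{\FF_p}K(L;A_1,A_2)/p\le d\,([L:\QQ_p]+2).
\]
\end{theorem}

\begin{proof}
We work over $L$, and write $e=e_L$. By the Euler characteristic formula, $H^1(L,T^*(1))$ is generated by $d([L:\QQ_p]+2)$ elements. The upper bound follows from Theorem~\ref{thm:general}.

Take $K_1$ so that the $p$-torsion points of $A_1$, $A_2$ and their duals are rational. Choose a point of $\G'^0[p]$ outside the multiplicative part. It generates a flat subgroup of order $p$ which is neither \'etale nor multiplicative. Dually, $\G_1[p]$ has a quotient of order $p$ with the same property.

Let $\Em,\Em'$ be the Breuil--Kisin modules of $\G_1,\G'$ over $\oh_L$. These two group schemes give a primitive vector $w\in\Em'/p$ and a surjection $\lambda:\Em/p\to k_L[[u]]$ such that
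\[
\Phi'(\varphi^*w)=\alpha u^aw,\qquad\lambda\circ\Phi=\beta u^b\varphi^*\lambda,\qquad\alpha,\beta\in k_L[[u]]^\times .
\]
The numbers $a/e$ and $b/e$ are valuations of Oort--Tate parameters, normalized by $v(p)=1$. They lie strictly between $0$ and $1$ and do not depend on $L$. Put
\[
n=\big\lfloor\min(a,b,e-a,e-b)/p\big\rfloor .
\]

For $f\in u^{-n}k_L[[u]]$, let $\mu_f=f\,w\otimes\lambda$ and $C_f=\Phi'\varphi^*\mu_f-\mu_f\Phi$. Then
\begin{align*}
C_f&=\big(\alpha u^a\varphi(f)-\beta u^bf\big)\,w\otimes\varphi^*\lambda,\\
u^e\Phi'^{-1}C_f\Phi^{-1}&=\big(\beta^{-1}u^{e-b}\varphi(f)-\alpha^{-1}u^{e-a}f\big)\,\varphi^*w\otimes\lambda
\end{align*}
are both integral. By Lemma~\ref{lem:Y} and \eqref{eq:extBK}, we get an additive map
\[
u^{-n}k_L[[u]]/k_L[[u]]\longrightarrow\F/p,\qquad f\longmapsto C_f .
\]
If $f$ lies in its kernel, then $\mu_f$ differs by an integral map from a morphism of \'etale $\varphi$-modules. So the kernel has dimension at most $d$ over $\FF_p$.

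The extension modulo $p$ defined by $C_f$ is split by $\mu_f$ after inverting $u$. By \S\ref{ss:BT}, its generic fibre splits. Hence $C_f$ maps to zero in $H^1_f(L,T^*(1))/p\subseteq H^1(L,T^*(1)/p)$. The exact sequence $\Delta[p]\to\F/p\to H^1_f(L,T^*(1))/p$ now gives
\[
\dim\Delta[p]\ge n[k_L:\FF_p]-d .
\]
The quotient $\Delta/\Delta_e$ is generated by $d$ elements, because $H^1_f/H^1_e$ is free of rank at most $d$. By Proposition~\ref{prop:inject},
\[
\dim K(L;A_1,A_2)/p\ge\dim\Delta_e[p]\ge n[k_L:\FF_p]-2d .
\]
Since $n$ is the integer part of a fixed positive multiple of $e$, the lower bound holds once $K_1$ is sufficiently ramified.
\end{proof}

\begin{corollary}\label{cor:cycle}
Suppose that neither reduction is ordinary, and let $L/K_1$ be finite.
\begin{enumerate}
\item If $A_i$ is the Jacobian of a pointed curve $C_i$ and $X=C_1\times C_2$, then the kernel of
\[
\widehat{\CH_0(X_L)}\longrightarrow H^4(X_L,\ZZ_p(2))
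\]
contains an $\FF_p$-vector space of dimension at least $c[L:\QQ_p]-b_2(X)-b_3(X)$.
\item If one of the reductions is supersingular and $[L:K_1]$ is large, some sum of cup products $\kappa(a_1)\cup\kappa(a_2)$ with $a_i\in A_i(L)$ is nonzero in $\Ext^2(\ZZ_p,T)$ and zero in $H^2(L,T)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For a lattice $\Lambda$ of rank $r$, both $H^2(L,\Lambda)$ and the torsion of $H^1(L,\Lambda)$ are generated by $r$ elements. So the torsion of $H^4(X_L,\ZZ_p(2))$ is generated by $b_2(X)+b_3(X)$ elements. Now (1) follows from \eqref{eq:RS} and Theorem~\ref{thm:growth}.

In case (2), Theorem~\ref{thm:duality} and Proposition~\ref{prop:right} show that the cup products generate the dual of $\Delta$ inside $\Ext^2(\ZZ_p,T)$. For large $L$ this group needs more than $d$ generators, so it does not embed in $H^2(L,T)$.
\end{proof}

The cup products in (2) are defined by lattices with weights in $[0,2]$. The same sum is therefore nonzero in the Yoneda group of that smaller category and, for $p>3$, in the $\Ext^2$ group of strongly divisible modules constructed in \cite{CGM}.

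\end{document}
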